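\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\li}{\operatorname{Li}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\def\Z{{\mathbb Z}} \def\F{{\mathbb F}} \def\Q{{\mathbb Q}} \def\PP{{\mathbb P}}
\def\cL{\mathcal L} \def\cN{\mathcal N}
\def\E{\widetilde{E}}
\def\cq#1{\Q(\zeta_{#1})}
\def\pE{\pi_E(x;f,a)}
\def\dE{\delta_E(f,a)}
\def\le{\leqslant} \def\ge{\geqslant} \def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title[Cyclic reduction in arithmetic progressions]{The arithmetic progressions that contain primes of cyclic reduction of an elliptic curve}
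\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05; Secondary 11F80, 11N13, 11R45}
\keywords{Cyclic reduction, primes in arithmetic progressions, division fields, Chebotarev density theorem}

\begin{abstract}
For an arbitrary elliptic curve over $\Q$ we determine, unconditionally, all classes $a$ modulo $f$ that contain infinitely many primes of cyclic reduction. There are exactly two obstructions, and both come from the $2$-, $3$- and $5$-division fields. Every other class contains the predicted proportion of such primes, and we bound this proportion from below independently of the curve. This solves the problem posed by Akbal and G\"ulo\u glu and proves a conjecture of Jones and Lee. With the recently obtained zero-free half-plane for Dedekind zeta functions, the asymptotic formula holds with a power saving for $f\le x^{1/16}$, and on average for $f\le x^{1/8}$. Under GRH these exponents become $1/4-\eps$ and $1/2-\eps$.
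\end{abstract}

\maketitle

\section{Introduction}
\subsection{History of the problem}
Let $E/\Q$ be an elliptic curve of conductor $N_E$, and let $K_n=\Q(E[n])$ be its $n$-division field. A prime $p\nmid N_E$ is a prime of \emph{cyclic reduction} if the group $\E(\F_p)$ of points on the reduced curve is cyclic.

Serre \cite{Se78} showed under GRH that these primes have density $\sum_n \mu(n)/[K_n:\Q]$, and observed that the density vanishes only when $K_2=\Q$. Murty \cite{Mu} removed GRH for curves with complex multiplication (CM). For any curve with $K_2\ne\Q$, Gupta and Murty \cite{GM} found $\gg x/(\log x)^2$ such primes up to $x$ unconditionally. Cojocaru \cite{Co} obtained Serre's formula from a zero-free half-plane $\Re s>3/4$, and Cojocaru and Murty \cite{CoMu} reached the error term $O(x^{5/6}(\log x)^{2/3})$ under GRH.

Akbal and G\"ulo\u glu \cite{AG} asked which arithmetic progressions contain infinitely many primes of cyclic reduction. For coprime positive integers $a$ and $f$, put
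\[
\pE=\#\{p\le x: p\nmid 2N_E,\ p\equiv a \bmod f,\ \E(\F_p)\text{ is cyclic}\}.
\]
Let $\sigma_a$ be the automorphism $\zeta_f\mapsto\zeta_f^a$ of $\cq f$. The expected density is
\begin{equation}\label{density}
\dE=\sum_{n\ge1}\frac{\mu(n)\gamma_{a,f}(K_n)}{[K_n\cq f:\Q]},
\end{equation}
where $\gamma_{a,f}(K_n)$ is $1$ or $0$ according as $\sigma_a$ is or is not trivial on $K_n\cap\cq f$. Their Theorems 1 and 2 give $\pE\gg x/(\log x)^{2+A}$ for $f\ll(\log x)^A$, provided that $(a-1,f)$ is a power of $2$ and certain conditions on $K_2$ hold. Their Theorem 3 is an asymptotic formula under GRH for non-CM curves, with error $O(x^{5/6}(\log x)^{2/3})$ when $E$ and $f$ are fixed. They proved $\dE>0$ for non-CM curves with $K_2\neq\Q$ when $f$ is coprime to $N_E$ and to Serre's constant, and for CM curves in some cases. Brau \cite{Brau} had earlier proved positivity for Serre curves. Later, Wong \cite{Wong} obtained the asymptotic formula unconditionally for CM curves, and saved a power of $\log x$ in the conditional error terms.

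Conjecture 3 of \cite{AG} predicts that a class is deficient only if some $K_d$ with $d\ge2$ lies in $\cq f$ and is fixed by $\sigma_a$. Jones and Lee \cite{JL} disproved this with a family of curves for which $K_2$ and $K_3$ are abelian. By a computer search they showed that no further examples occur in infinite families parametrized by modular curves. This leaves open the curves that come from modular curves with finitely many rational points. They also conjectured that $\pE\sim\dE\li(x)$ whenever $\dE>0$.

\subsection{The goal of this paper}
We answer the question of Akbal and G\"ulo\u glu for every curve and every progression, and then make the answer uniform in the modulus and the curve.

We identify Galois characters of order at most $2$ with primitive Dirichlet characters. For such a character $\eta$ and a sign $\epsilon$, the notation $\eta(a)=\epsilon$ will mean that \emph{the conductor of $\eta$ divides $f$ and its value at $a$ is $\epsilon$}. We call the class $a$ modulo $f$ \emph{obstructed} for $E$ if one of the following holds.
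\begin{enumerate}
\item[(O1)] For some $\ell\in\{2,3,5\}$, the field $K_\ell$ lies in $\cq f$ and $\sigma_a$ is trivial on it.
\item[(O2)] The field $K_2$ is quadratic, with character $\chi$; the Galois module $E[3]$ is a direct sum of two characters $\psi_1,\psi_2$; and for each $i\in\{1,2\}$,
\[
\psi_i(a)=1\qquad\text{or}\qquad(\chi\psi_i)(a)=-1.
\]
\end{enumerate}
The first is the obstruction of \cite{AG}. The second is the phenomenon found in \cite{JL}. In their main example $K_2=\Q(\sqrt{-6})$, $K_3=\Q(\sqrt{-3})$, $f=8$ and $a=3$. We shall prove that there are no others.

\subsection{Unconditional results}
\begin{theorem}\label{T:main}
Let $E/\Q$ be any elliptic curve, and let $(a,f)=1$. The following are equivalent.
\begin{enumerate}
\item[(i)] The group $\E(\F_p)$ is cyclic for infinitely many primes $p\equiv a\bmod f$.
\item[(ii)] It is cyclic for at least one prime $p\equiv a\bmod f$ with $p\nmid 30N_E$.
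\item[(iii)] The class $a$ modulo $f$ is not obstructed.
\item[(iv)] The density $\dE$ is positive.
\end{enumerate}
When these conditions hold, $\pE\sim\dE\li(x)$ as $x\to\infty$.
\end{theorem}

Condition (O2) forces $K_6$ to be abelian. Hence Conjecture 3 of \cite{AG} is true for every curve with $K_6$ non-abelian. If none of $K_2,K_3,K_5$ is abelian, then every reduced class contains a positive proportion of primes of cyclic reduction.

As an illustration, take the case that \cite{AG} singles out as inaccessible to the sieve: the maximal abelian subfield of $K_2$ is $\Q(\sqrt{21})$, and the class is $5$ modulo $7$. By Theorem \ref{T:main}, this class contains infinitely many primes of cyclic reduction unless $K_2=\Q(\sqrt{21})$ and $K_3=\Q(\sqrt{-3})$.

A density that does not vanish cannot be very small.

\begin{theorem}\label{T:density}
There is an absolute constant $c>0$ such that, for every elliptic curve $E/\Q$ and every unobstructed class $a$ modulo $f$,
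\[
\dE\ge\frac{c}{\varphi(f)}\prod_{\ell\mid(a-1,f)}\Bigl(1-\frac1\ell\Bigr)^{8}.
\]
If $E$ has no CM, then $\dE\asymp_E1/\varphi(f)$ for all unobstructed classes.
\end{theorem}

The first bound does not involve $E$ at all. For CM curves the product cannot simply be omitted; see Remark \ref{R:CM}.

The difficulty in these theorems is that the intersections of division fields have not been classified. We avoid classifying them. We work over the maximal abelian extension of $\Q$, and show that the non-abelian fields $K_\ell$ can never combine to obstruct a congruence class. The use of inertia at $\ell$ to separate $K_\ell$ from the other division fields goes back to Serre \cite{Se72}. Related independence arguments appear in \cite{CS}, in Kani's appendix to \cite{AG}, and in the work of Lee, Mayle and Rakvi \cite{LMR} on the obstructions in Koblitz's conjecture.

\subsection{Results that use a zero-free half-plane}
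From now on $E$ is given by
\[
Y^2=X^3+AX+B,\qquad A,B\in\Z,
\]
where no prime $p$ satisfies both $p^4\mid A$ and $p^6\mid B$. This model is minimal at every $p\ge5$. Put $H=2+|A|+|B|$, so that $\log N_E\ll\log H$. For $1/2\le\theta<1$, let $Z(\theta)$ be the statement that the Dedekind zeta functions of the fields $K_n\cq f$ have no zeros with $\Re s>\theta$. Thus $Z(1/2)$ is GRH for these fields.

\begin{theorem}\label{T:uniform}
Assume $Z(\theta)$. For $x\ge2$ and $(a,f)=1$,
\begin{equation}\label{individual}
\pE=\dE\li(x)+O\bigl(x^{(1+\theta)/2}\log(fxH)\bigr).
\end{equation}
Moreover, for $1\le F\le x^{1-\theta}$,
\begin{equation}\label{average}
\sum_{f\le F}\max_{(a,f)=1}\bigl|\pE-\dE\li(x)\bigr|\ll x\Bigl(\frac{F}{x^{1-\theta}}\Bigr)^{1/3}\log^3(xH).
\end{equation}
The implied constants depend only on $\theta$.
\end{theorem}

Under GRH, \eqref{individual} lowers the exponent $5/6$ of \cite{CoMu,AG,Wong} to $3/4$. The estimate \eqref{average} is then a Bombieri--Vinogradov theorem of level $1/2$, whereas the error term in \cite[Theorem 3]{AG} exceeds the main term once $f>x^{1/4}$.

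Theorem \ref{T:uniform} has content for every $\theta<1$, and such half-planes are now available. Building on the work of OpenAI \cite{OA} and on its extension to number fields by Cureton and Thorner, Liu \cite[Main theorem]{Liu} shows that the Dedekind zeta function of every number field is free of zeros in $\Re s>0.874886\ldots$. In particular $Z(0.8749)$ holds.

\begin{corollary}\label{C:main}
There is an absolute constant $\eta>0$ with the following properties.
\begin{enumerate}
\item[(a)] Uniformly for all unobstructed classes with $f\le x^{1/16}$,
\[
\pE=\dE\li(x)\bigl(1+O_E(x^{-\eta})\bigr).
\]
\item[(b)] The left side of \eqref{average} is $O_E(x^{1-\eta})$ for $F=x^{1/8}$.
\item[(c)] Every unobstructed class contains a prime of cyclic reduction which is $O((f\log H)^{16})$, with an absolute implied constant.
\end{enumerate}
Under GRH, the exponents $1/16$, $1/8$ and $16$ may be replaced by $1/4-\eps$, $1/2-\eps$ and $4+\eps$, with $\eta$ and the constants depending on $\eps$.
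\end{corollary}

Part (a) replaces the lower bounds in Theorems 1 and 2 of \cite{AG} by an asymptotic formula, for all admissible classes and for moduli up to a power of $x$.

\begin{rem}
The paper \cite{Liu} is a recent preprint. It is used only in Corollary \ref{C:main}, and Theorems \ref{T:main}--\ref{T:uniform} do not depend on it. Under GRH one expects the asymptotic formula for \emph{every} $f\le x^{1/2-\eps}$. We reach this range only on average over $f$.
\end{rem}

\section{Proof of Theorem \ref{T:density}}
\subsection{Preliminaries}
The letters $\ell,p,q$ denote primes. Let $\Gamma=\Gal(\overline\Q/\Q)$, with Haar measure $\vol$ of total mass $1$, and let $\Gamma'=\Gal(\overline\Q/\Q^{\rm ab})$. Let $\rho_\ell:\Gamma\to\GL_2(\F_\ell)$ give the action on $E[\ell]$, and put $G_\ell=\rho_\ell(\Gamma)$. Then $\rho_\ell(\Gamma')$ is the commutator subgroup $G_\ell'$. The character $\det\rho_\ell$ is cyclotomic, hence surjective. For odd $\ell$, complex conjugation has eigenvalues $1$ and $-1$.

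Two observations will be used repeatedly. A quadratic twist changes neither the restriction of $\rho_\ell$ to $\Gamma'$ nor its projective image. Also, a non-scalar matrix has abelian centralizer in $\GL_2$, so the centre of a non-abelian subgroup consists of scalars.

We quote the following results.
\begin{enumerate}
\item[\bf 1.] (\cite[Theorem 1.1]{GL}) If $n\ge2$ and $K_n/\Q$ is abelian, then $n\in\{2,3,4,5,6,8\}$.
\item[\bf 2.] (Dickson; see \cite[Propositions 15 and 16]{Se72}) A subgroup of $\GL_2(\F_\ell)$ of order divisible by $\ell$ contains $\SL_2(\F_\ell)$ or lies in a Borel subgroup. A subgroup of order prime to $\ell$ has projective image cyclic, dihedral, $A_4$, $S_4$ or $A_5$.
\item[\bf 3.] (\cite{Maz}, \cite[\S8.4]{Se81}, \cite{BPR}) If $E$ has no CM and $\ell>37$, then $G_\ell$ is $\GL_2(\F_\ell)$ or lies in the normalizer of a non-split Cartan subgroup. By \cite{Se72}, the first alternative holds for all but finitely many $\ell$.
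\item[\bf 4.] If $E$ has CM, it has potentially good reduction everywhere. The discriminant of its endomorphism ring has no prime factor $\ell>163$, so for such $\ell$ the group $G_\ell$ lies in the normalizer of a Cartan subgroup (see \cite[\S4.5]{Se72}).
\end{enumerate}

Put
\[
\Sigma=\{\sigma\in\Gamma:\sigma|_{\cq f}=\sigma_a\},\qquad B_n=\{\sigma\in\Sigma:\sigma|_{K_n}=1\}.
\]
Then $\vol(\Sigma)=1/\varphi(f)$ and
\begin{equation}\label{deltan}
\delta_n(f,a):=\vol(B_n)=\frac{\gamma_{a,f}(K_n)}{[K_n\cq f:\Q]}.
\end{equation}
The series \eqref{density} converges absolutely, for instance by \eqref{degree} below, whose proof does not use this section. Since $B_n=\bigcap_{\ell\mid n}B_\ell$ for square-free $n$, inclusion-exclusion gives
\begin{equation}\label{limit}
\dE=\lim_{z\to\infty}\vol(\Omega_z),\qquad\text{where }\ \Omega_z=\Sigma\setminus\bigcup_{\ell\le z}B_\ell.
\end{equation}

\subsection{The abelian division fields}
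\begin{lemma}\label{L:abelian}
If the class $a$ modulo $f$ is obstructed, then $\Sigma=B_2\cup B_3\cup B_5$. If it is not, then some $\sigma\in\Sigma$ is non-trivial on every $K_\ell$ that is abelian over $\Q$.
\end{lemma}
\begin{proof}
Condition (O1) says that $B_\ell=\Sigma$ for some $\ell\le5$. Under (O2), an element $\sigma\in\Sigma$ with $\chi(\sigma)=-1$ has $\psi_1(\sigma)=\psi_2(\sigma)=1$. Hence $\Sigma=B_2\cup B_3$ in that case.

Conversely, suppose that (O1) fails and that $\Sigma$ is covered by the sets $B_\ell$ with $K_\ell$ abelian. We must derive (O2). By Fact 1 these $\ell$ are at most $5$, so at least two of them are needed. As $K_{10}$ and $K_{15}$ are non-abelian, they are $2$ and $3$.

Let $U=\Gal(\overline\Q/\cq f)$. The sets $B_2$ and $B_3$ are cosets of proper subgroups of $U$, and they cover the coset $\Sigma$ of $U$. They must therefore be the two cosets of a single subgroup
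\begin{equation}\label{samekernel}
U\cap\ker\rho_2=U\cap\ker\rho_3
\end{equation}
of index $2$ in $U$. In particular the abelian group $G_2\subseteq S_3$ has even order, so $K_2$ is quadratic. Let $\chi$ be its character. The group $G_3$ commutes with complex conjugation, so it preserves both eigenlines, and $E[3]=\psi_1\oplus\psi_2$.

By \eqref{samekernel}, for each $i$ either $\psi_i$ or $\chi\psi_i$ is trivial on $U$, that is, has conductor dividing $f$. An element $\sigma\in B_3$ has $\psi_i(\sigma)=1$ and $\chi(\sigma)=-1$. Hence $\psi_i(a)=1$ or $(\chi\psi_i)(a)=-1$.
\end{proof}

\subsection{The primes 2, 3 and 5}
Put $\Gamma_\ell=\Gamma'\cap\ker\rho_\ell$ and $c_\ell=[\Gamma':\Gamma_\ell]=|G'_\ell|$. A group can be covered by two cosets of index $2$, or by three of index $3$. The next lemma rules out both configurations.

\begin{lemma}\label{L:small}
\emph{(a)} We have $c_5\ne3$. \emph{(b)} If $c_3=c_5=2$, then $\Gamma_3\ne\Gamma_5$.
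\end{lemma}
\begin{proof}
(a) Suppose $G_5'$ is generated by an element $u$ of order $3$. Then $\F_5[u]\simeq\F_{25}$, and $G_5$ normalizes the Cartan subgroup $C=\F_5[u]^\times$. The only involution in $C$ is $-1$, so complex conjugation $\kappa$ lies outside $C$. Hence $G_5$ is generated by $\kappa$ and $G_5\cap C$. For $g\in G_5\cap C$ we have $g^4=\kappa g\kappa^{-1}g^{-1}\in G_5'$. Thus $g^{12}=1$ and $\det g=g^6=\pm1$. As $\det\kappa=-1$, the determinant is not surjective, a contradiction.

(b) Suppose $c_3=c_5=2$ and $\Gamma_3=\Gamma_5$. The only involution in $\SL_2(\F_3)$ is $-1$, so $G_3'=\{\pm1\}$. Squares in $G_3$ are then central, hence scalar. The projective image of $G_3$ is therefore a non-cyclic subgroup of exponent $2$ in $\PGL_2(\F_3)\simeq S_4$. It cuts out a biquadratic field $M$.

Since $\Gamma_3=\Gamma_5$, a commutator in $\Gamma$ is killed by $\rho_3$ if and only if it is killed by $\rho_5$. So $\rho_3(\sigma)$ is central in $G_3$ if and only if $\rho_5(\sigma)$ is central in $G_5$. In other words, the two projective representations cut out the same field $M$. Scalars have square determinant, so $M$ contains $\sqrt{-3}$ and $\sqrt5$. Hence $M=\Q(\sqrt{-3},\sqrt5)$.

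Let $D\subseteq G_3$ be a decomposition group at $5$. Since $G_3$ is a $2$-group, the ramification is tame. Thus $D$ is generated by a generator $\tau$ of inertia and a Frobenius element $\phi$, with $\phi\tau\phi^{-1}=\tau^5$. But $\tau^2=\pm1$, so $\tau^5=\tau$ and $D$ is abelian. On the other hand, $5$ is inert in $\Q(\sqrt{-3})$ and ramified in $\Q(\sqrt5)$, so $D$ maps onto $\Gal(M/\Q)$. Then $G_3$ is generated by $D$ and scalars, and is abelian. This contradicts $c_3=2$.
\end{proof}

\begin{lemma}\label{L:235}
Every coset of $\Gamma'$ in $\Gamma$ contains an element that is non-trivial on each non-abelian field among $K_2,K_3,K_5$.
\end{lemma}
\begin{proof}
Consider only those $\ell\le5$ with $c_\ell>1$. If $2$ is among them, then $c_2=3$. In the given coset, the elements that are trivial on $K_\ell$ form the empty set or a coset of $\Gamma_\ell$. If no $c_\ell$ equals $2$, then by Lemma \ref{L:small}(a) these sets have total relative measure at most $\frac13+\frac13+\frac14<1$.

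Otherwise write $\{3,5\}=\{j,k\}$ with $c_j=2$. The given coset contains a coset of $\Gamma_j$ whose elements are all non-trivial on $K_j$, and we work inside it. If $c_2=3$, then $[\Gamma_j:\Gamma_j\cap\Gamma_2]=3$, so the elements trivial on $K_2$ have relative measure at most $\frac13$. If $c_k>1$, then $\Gamma_j\not\subseteq\Gamma_k$ by Lemma \ref{L:small}(b), so those trivial on $K_k$ have relative measure at most $\frac12$. Since $\frac13+\frac12<1$, some element remains.
\end{proof}

\subsection{The primes $\ell\ge7$}
\begin{lemma}\label{L:inertia}
Let $\ell\ge7$ and $\ell\nmid|G_\ell|$. After replacing $E$ by a quadratic twist, we can find $\tau\in\Gamma$ with the following properties.
\begin{enumerate}
\item[(a)] If $E$ has potentially good reduction at $\ell$, then $\rho_q(\tau)=1$ for all $q\ne\ell$, and $\rho_\ell(\tau)$ has order at least $(\ell-1)/4$ in $\PGL_2(\F_\ell)$.
\item[(b)] Otherwise, $\rho_q(\tau)^q=1$ for all $q\ne\ell$, and $\rho_\ell(\tau)=\diag(b,1)$ in a suitable basis, where $b$ is a primitive root modulo $\ell$.
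\end{enumerate}
\end{lemma}
\begin{proof}
We take $\tau$ in an inertia group at $\ell$. This group acts tamely and semisimply on $E[\ell]$, since $\ell\nmid|G_\ell|$.

In case (b), a twist of $E$ is a Tate curve over $\Q_\ell$. Inertia acts unipotently on $E[q]$, and on $E[\ell]$ through the cyclotomic character and the trivial one. This gives (b).

In case (a), $E$ acquires good reduction over the extension $L$ of $\Q_\ell^{\rm nr}$ of degree $e=12/(12,v_\ell(\Delta_E))\in\{1,2,3,4,6\}$; see \cite[\S5.6]{Se72}. Twisting by $\ell$ adds $6$ to $v_\ell(\Delta_E)$ modulo $12$, so we may assume $e\in\{1,3,4\}$. The group $I=\Gal(\overline\Q_\ell/L)$ acts trivially on $E[q]$ for $q\ne\ell$. Its action on $E[\ell]$ is described in \cite[\S\S1.9--1.11]{Se72}.

If the reduction is ordinary, $I$ acts through the cyclotomic character and the trivial one. Its projective image is cyclic of order $(\ell-1)/(e,\ell-1)$.

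If the reduction is supersingular, normalize the valuation by $v(L^\times)=\Z$, and consider the Newton polygon of multiplication by $\ell$ in the formal group. It joins $(1,e)$ to $(\ell^2,0)$, and its only other possible vertex is $(\ell,r)$ with $0<r<e$. Such a vertex would give torsion points of valuation $r/(\ell^2-\ell)$. Since $r<\ell$, this would force wild ramification. So the polygon is a segment, and $I$ acts through the $e$-th power of a fundamental character $I\twoheadrightarrow\F_{\ell^2}^\times$. Its projective image is cyclic of order $(\ell+1)/(e,\ell+1)$. In both cases (a) follows.
\end{proof}

\begin{lemma}\label{L:new}
For every $\ell\ge7$, some element of $\Gamma'$ is non-trivial on $K_\ell$ and trivial on $K_q$ for all $q<\ell$.
\end{lemma}
\begin{proof}
Suppose first that $\ell$ divides $|G_\ell|$. Then $\ell$ divides $|G_\ell'|$. This is clear if $G_\ell\supseteq\SL_2(\F_\ell)$, and in the Borel case it holds because complex conjugation inverts the unipotent elements. Take $\sigma\in\Gamma'$ with $\rho_\ell(\sigma)$ of order $\ell$. The integer $k=\prod_{q<\ell}|\GL_2(\F_q)|$ is prime to $\ell$, so $\sigma^k$ is as required.

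Now let $\ell\nmid|G_\ell|$. The assertion is unaffected by quadratic twists, so we may take $\tau$ as in Lemma \ref{L:inertia}. By Fact 1, $G_\ell$ is non-abelian. In case (a), $\rho_\ell(\tau)$ is not scalar, hence not central. A commutator $[\tau,g]=\tau g\tau^{-1}g^{-1}$ with suitable $g\in\Gamma$ is then as required.

In case (b), the projective image is non-cyclic and has an element of order $\ell-1\ge6$. By Fact 2 it is dihedral, and some $g\in\Gamma$ inverts the projective image of $\tau$. Comparing eigenvalues, we get $\rho_\ell(g\tau g^{-1})=\diag(1,b)$. Let $k$ be the product of the odd primes below $\ell$, and put $\sigma=[\tau^k,g]^3$. Then $\sigma$ is trivial on $K_q$ for odd $q<\ell$, because $\tau^k$ is. It is trivial on $K_2$ because $|G_2'|$ divides $3$. Finally $\rho_\ell(\sigma)=\diag(b^{3k},b^{-3k})\ne1$, because $3k$ is odd and $b$ has even order.
\end{proof}

For large $\ell$ we need a quantitative version. Given $163<\ell\le z$, let $\cN_\ell$ be the group of those $\sigma\in\Gamma'$ that are trivial on $K_q$ for all $q\le z$ with $q\neq\ell$. Put $n_\ell=|\rho_\ell(\cN_\ell)|$.

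\begin{lemma}\label{L:large}
We have $n_\ell\ge(\ell-1)/8$. If $G_\ell=\GL_2(\F_\ell)$, then $n_\ell=\ell(\ell^2-1)$.
\end{lemma}
\begin{proof}
Let $G_\ell=\GL_2(\F_\ell)$, and let $W$ be the intersection of the groups $\ker\rho_q$ with $q\le z$, $q\ne\ell$. By Fact 2, every non-abelian composition factor of $\Gamma/W$ is $A_5$ or $\PSL_2(\F_q)$ with $q\ne\ell$. Since $G_\ell/\rho_\ell(W)$ is a quotient of $\Gamma/W$, the factor $\PSL_2(\F_\ell)$ must occur in $\rho_\ell(W)$. By Fact 2 again, $\rho_\ell(W)\supseteq\SL_2(\F_\ell)$. The latter group is perfect, and commutators of elements of $W$ lie in $\cN_\ell$. Hence $\rho_\ell(\cN_\ell)=\SL_2(\F_\ell)$.

Otherwise, by Facts 3 and 4, $G_\ell$ lies in the normalizer of a Cartan subgroup $C$. Case (b) of Lemma \ref{L:inertia} cannot occur. For CM curves this is Fact 4. For other curves $C$ is non-split, so all orders in the projective image divide $\ell+1$. Twist $E$ and take $\tau$ as in case (a). Then $\rho_\ell(\tau^2)$ lies in $C$, and the ratio of its eigenvalues has order at least $(\ell-1)/8$. By Fact 1 there is $g\in\Gamma$ with $\rho_\ell(g)\notin C$, and conjugation by $\rho_\ell(g)$ interchanges the eigenvalues. Therefore $[\tau^2,g]\in\cN_\ell$ has image of order at least $(\ell-1)/8$.
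\end{proof}

\subsection{Positivity of the density}
\begin{proof}[Proof of Theorem \ref{T:density}]
By Lemma \ref{L:abelian}, some $\sigma\in\Sigma$ is non-trivial on all abelian $K_\ell$. Multiplication by elements of $\Gamma'$ preserves both $\Sigma$ and this property. By Lemma \ref{L:235} we may therefore assume $\sigma\in\Omega_5$. For $\ell=7,11,\dots,163$ in turn, if $\sigma$ is trivial on $K_\ell$, we multiply it by the element of Lemma \ref{L:new}. This shows that $\Omega_{163}$ is not empty.

Let $\PP=\varphi(f)\vol$ be the probability measure on $\Sigma$. Membership of $\sigma\in\Sigma$ in $\Omega_{163}$ depends only on $\rho_\ell(\sigma)$ for $\ell\le163$. Hence
\[
\PP(\Omega_{163})\ge c_0:=\prod_{\ell\le163}|\GL_2(\F_\ell)|^{-1}.
\]

Fix $z>163$. In the rest of the proof $\ell$ runs over the primes in $(163,z]$. For each $\ell$, let $\nu_\ell$ run over $n_\ell$ elements of $\cN_\ell$ with distinct images under $\rho_\ell$, and put $\nu=\prod_\ell\nu_\ell$, in increasing order of $\ell$. If $\sigma\in\Omega_{163}$, then $\sigma\nu\in\Omega_{163}$ and $\rho_\ell(\sigma\nu)=\rho_\ell(\sigma)\rho_\ell(\nu_\ell)$. This matrix is the identity for at most one $\nu_\ell$, and for none unless $\sigma$ fixes $\zeta_\ell$. Since $\PP$ is invariant under translation by $\nu$, averaging over $\nu$ gives
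\begin{equation}\label{averaged}
\PP(\Omega_z)\ge\int_{\Omega_{163}}\ \prod_{\ell:\,\sigma\zeta_\ell=\zeta_\ell}\Bigl(1-\frac1{n_\ell}\Bigr)\,d\PP(\sigma).
\end{equation}

If $\ell\mid f$, then $\sigma$ fixes $\zeta_\ell$ exactly when $\ell\mid a-1$. If $\ell\nmid f$, this event has probability $1/(\ell-1)$. By Lemma \ref{L:large}, the function
\[
T(\sigma)=\sum_{\ell\nmid f,\ \sigma\zeta_\ell=\zeta_\ell}\frac1{n_\ell}
\]
has mean at most $\sum_{\ell>163}8/(\ell-1)^2<1$. So $T\le2/c_0$ on a subset of $\Omega_{163}$ of measure at least $c_0/2$. Using $1-t\ge e^{-2t}$ for $0\le t\le\frac12$, we deduce from \eqref{averaged} that
\[
\PP(\Omega_z)\ge\frac{c_0}{2}\,e^{-4/c_0}\prod_{\ell\mid(a-1,f)}\Bigl(1-\frac1{n_\ell}\Bigr).
\]
The bound $n_\ell\ge(\ell-1)/8$ and \eqref{limit} now give the first assertion. If $E$ has no CM, then $n_\ell=\ell(\ell^2-1)$ outside a finite set of primes depending only on $E$, so the last product is $\gg_E1$. The upper bound $\dE\le1/\varphi(f)$ is clear from \eqref{limit}.
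\end{proof}

\begin{rem}\label{R:CM}
Let $E$ have CM by an order $\mathcal O$, and suppose $K_2,K_3,K_5$ are non-abelian, so that no class is obstructed. Take $a=1$, and let $f$ be divisible by the discriminant of $\mathcal O$ and by all primes up to $z$. By the open image theorem for CM curves \cite[\S4.5]{Se72}, there is $\ell_0=\ell_0(E)$ such that $\Sigma$ maps onto the product of the norm one subgroups of $(\mathcal O/\ell\mathcal O)^\times$ over $\ell_0<\ell\le z$. These have order $\ell\pm1$. Hence $\varphi(f)\delta_E(f,1)\ll_E1/\log z$.
\end{rem}

\section{Proof of Theorem \ref{T:main}}
For $p\nmid6N_E$, let $d_p$ be the largest integer $n$ such that $\E(\F_p)$ contains $(\Z/n\Z)^2$. The group is cyclic if and only if $d_p=1$. Also, $n\mid d_p$ if and only if $p$ splits completely in $K_n$, and in that case $n\mid p-1$ (cf.~\cite{CoMu}). Put
\[
\pi_n(x;f,a)=\#\{p\le x:p\nmid6N_E,\ p\equiv a\bmod f,\ n\mid d_p\},\qquad\pi_n(x)=\pi_n(x;1,1).
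\]

\subsection{Primes that split in a large division field}
To pass from densities to primes we need a bound for $\pi_n(x)$ that can be summed over $n$. This is a weak form of the Brun--Titchmarsh problem raised by Kowalski \cite{Kow}. We use Pad\'e approximation to a power series attached to the formal group. The Chudnovskys \cite{CC} used approximations of this kind in their proof of the isogeny theorem. The extraction of prime factors from a determinant is in the spirit of \cite{HB}.

Let $n\ge2$, let $u=1/X$, and let $R$ be the rational function of degree $n^2$ with $u(nP)=R(u(P))$. By the formulas for division polynomials \cite[Exercise 3.7]{Sil}, $R\in n^2u+u^2\Z[[u]]$. Let $S(u)=u/n^2+\cdots$ be the inverse of $R$ under composition, and put
\[
\Phi(w)=n^{-2}S(n^4w)=\sum_{k\ge1}b_kw^k.
\]
The differential $\omega=dX/Y$ satisfies $\omega^2=(du)^2/G(u)$, where $G(u)=u+Au^3+Bu^4$. Since $[n]^*\omega=n\omega$, we have
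\begin{equation}\label{ode}
n^2G(u)S'(u)^2=G(S(u)).
\end{equation}

\begin{lemma}\label{L:coeff}
The $b_k$ are integers, and $|b_k|\le(10Hn^2)^{2k}$.
\end{lemma}
\begin{proof}
The series $\Phi$ is the inverse of $n^{-4}R(n^2w)\in w+w^2\Z[[w]]$, so it has integer coefficients.

Put $r=1/(10H)$ and $I(v)=\int_0^v(1+As^4+Bs^6)^{-1/2}\,ds$. On the disc $|v|\le r$ we have $|I'(v)-1|\le1/10$. So $I$ is injective there, $|I(v)|\le11r/10$, and by Rouch\'e's theorem the image contains the open disc of radius $9r/10$. Hence $J(v)=I^{-1}(I(v)/n)$ is an odd holomorphic map of the disc $|v|<r$ into itself. With $u=v^2$ we have $\omega=\pm2\,dI$, and therefore $S(v^2)=J(v)^2$. Thus $S$ is holomorphic and bounded by $1$ for $|u|<r^2$. Cauchy's inequality gives the bound for $b_k$.
\end{proof}

\begin{lemma}\label{L:zero}
If $U,V\in\Q[w]$ have degree at most $m$ and are not both zero, then $V\Phi-U$ vanishes at $0$ to order at most $4m+2$.
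\end{lemma}
\begin{proof}
After rescaling, we may prove this for $S$ in place of $\Phi$. We may assume $V\ne0$. Put $\varrho=U/V$. The series $S$ is not rational, because $R(S(u))=u$ and $\deg R>1$. So $\varrho-S=\beta u^k+\cdots$ with $\beta\ne0$, and $\ord(VS-U)=k+\ord V$. We are done if $k\le1$. If $k\ge2$, then \eqref{ode} gives
\[
n^2G(u)\varrho'(u)^2-G(\varrho(u))=(2k-1)\beta u^k+\cdots.
\]
On multiplying the left side by $V^4$ we obtain
\[
n^2G(u)(U'V-UV')^2-UV^3-AU^3V-BU^4,
\]
a non-zero polynomial of degree at most $4m+2$. Hence $k+4\ord V\le4m+2$.
\end{proof}

\begin{lemma}\label{L:split}
For $n\ge2$ and $x\ge2$ we have, with an absolute implied constant,
\[
\pi_n(x)\ll\frac{x\log(nH)}{n^2\log x}.
\]
\end{lemma}
\begin{proof}
Put $M=\lfloor3x/n^2\rfloor$. If $p$ is counted by $\pi_n(x)$, then $N=|\E(\F_p)|/n^2$ is a positive integer, and $N\le M$ by Hasse's inequality. So we may assume $M\ge1$. Put $m=2M$, and consider the linear map
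\begin{equation}\label{pade}
(U,V)\longmapsto V\Phi-U\bmod w^{4m+3}
\end{equation}
on pairs of polynomials of degree at most $m$. By Lemma \ref{L:zero} it is injective. Its matrix therefore has a non-zero minor $\Delta$ of size $2m+2$. By Lemma \ref{L:coeff}, $\Delta$ is an integer and
\begin{equation}\label{minor}
\log|\Delta|\ll M^2\log(nH).
\end{equation}

Let $p$ be counted by $\pi_n(x)$, and let $\phi$ be the Frobenius endomorphism of the reduced curve. Since $p\nmid n$ and $\phi-1$ kills the $n$-torsion, $\phi-1=n\alpha$ for an endomorphism $\alpha$ of degree $N$ \cite[Corollary III.4.11]{Sil}. Write $u(\alpha P)=\varrho(u(P))$. Then $\varrho$ is a rational function of degree $N$ in characteristic $p$, with $\varrho(0)=0$.

In the formal parameter $t=-X/Y$ we have $t(\phi P)=t(P)^p$, so that $t(\phi P-P)\equiv-t(P)$ modulo $t(P)^p$. Now $u=t^2+\cdots$ is an even power series in $t$. It follows that
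\[
R(\varrho(u))\equiv u\bmod u^{(p+1)/2}.
\]
The coefficients of $S$ lie in $\Z[1/n]$, so we may apply its reduction to both sides. This gives $\varrho\equiv S\bmod u^{(p+1)/2}$ in characteristic $p$.

Suppose that $p\ge8m+5$, so that $(p+1)/2\ge4m+3$. After rescaling, the numerator and denominator of $\varrho$ give a non-zero pair of degree at most $N$ in the kernel of the reduction of \eqref{pade}. Its multiples by polynomials of degree at most $m-N$ also lie in this kernel. So the kernel has dimension greater than $M$, and $p^M\mid\Delta$.

By \eqref{minor}, the sum of $\log p$ over these primes is $O(M\log(nH))$. The primes below $8m+5$ contribute $O(M)$ by Chebyshev's bound. Hence
\[
\sum_{\substack{p\le x,\ p\nmid6N_E\\ n\mid d_p}}\log p\ll\frac{x\log(nH)}{n^2}.
\]
The lemma follows on using this at $x$ for the primes above $\sqrt x$, and at $\sqrt x$ for the others.
\end{proof}

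Letting $x\to\infty$ and using Chebotarev's theorem, we also obtain
\begin{equation}\label{degree}
\delta_n(f,a)\le\frac1{[K_n:\Q]}\ll\frac{\log(nH)}{n^2}.
\end{equation}

\subsection{Conclusion of the proof}
By M\"obius inversion, $\pE=\sum_n\mu(n)\pi_n(x;f,a)+O(1)$, where the error accounts for $p=3$. For $y\ge1$ we therefore have
\begin{equation}\label{decomp}
|\pE-\dE\li(x)|\le\Sigma_1+\Sigma_2+\Sigma_3\li(x)+O(1),
\end{equation}
where
\begin{gather*}
\Sigma_1=\sum_{n\le y}\mu^2(n)\bigl|\pi_n(x;f,a)-\delta_n(f,a)\li(x)\bigr|,\\
\Sigma_2=\sum_{n>y}\mu^2(n)\pi_n(x;f,a),\qquad\Sigma_3=\sum_{n>y}\mu^2(n)\delta_n(f,a).
\end{gather*}
Lemma \ref{L:split} and \eqref{degree} give
\begin{equation}\label{tail}
\Sigma_2+\Sigma_3\li(x)\ll\frac{x\log(yH)}{y\log x}.
\end{equation}
For fixed $E$, $f$ and $y$, Chebotarev's theorem gives $\Sigma_1=o(\li(x))$. Letting first $x$ and then $y$ tend to infinity, we conclude that
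\[
\pE=(\dE+o(1))\li(x).
\]
This proves the last assertion of Theorem \ref{T:main}, and shows that (iv) implies (i). Clearly (i) implies (ii). If $p$ is as in (ii), a Frobenius element at $p$ lies in $\Sigma$ and outside $B_2\cup B_3\cup B_5$, so (iii) holds by Lemma \ref{L:abelian}. Finally, (iii) implies (iv) by Theorem \ref{T:density}.\qed

\section{Proofs of Theorem \ref{T:uniform} and Corollary \ref{C:main}}
\subsection{Preliminaries}
\begin{lemma}\label{L:cheb}
Under $Z(\theta)$, for $x\ge2$,
\[
\pi_n(x;f,a)=\delta_n(f,a)\li(x)+O_\theta\bigl(x^\theta\log(nfxH)\bigr).
\]
\end{lemma}
\begin{proof}
If $\gamma_{a,f}(K_n)=0$, the count and the main term both vanish. Otherwise, apart from divisors of $6nfN_E$, we are counting the primes whose Frobenius in $L=K_n\cq f$ is a given central element. Let $n_L$ be the degree of $L$, and $D_L$ its absolute discriminant. The number of these primes is
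\begin{equation}\label{LO}
\frac{\li(x)}{n_L}+O_\theta\Bigl(x^\theta\Bigl(\frac{\log D_L}{n_L}+\log x\Bigr)\Bigr).
\end{equation}
For $\theta=1/2$ this is the theorem of Lagarias and Odlyzko \cite{LO} in the form of \cite[Th\'eor\`eme 4]{Se81}. The hypothesis enters its proof only through the sum over zeros $\rho$ of $\zeta_L$ in the explicit formula. Under $Z(\theta)$, the functional equation gives $1-\theta\le\Re\rho\le\theta$ for the non-trivial zeros. There are $O(\log D_L+n_L\log(|t|+2))$ of them with $|\Im\rho-t|\le1$. Hence
\[
\sum_{|\Im\rho|\le x}\frac{|x^\rho|}{|\rho|}\ll_\theta x^\theta(\log x)(\log D_L+n_L\log x),
\]
and the same partial summation gives \eqref{LO} for general $\theta$.

Finally, $n_L\le n^4f$, and only divisors of $nfN_E$ ramify in $L$. So $n_L^{-1}\log D_L\ll\log(nfH)$ by \cite[Proposition 6]{Se81}.
\end{proof}

\subsection{A single modulus}
For $1\le y\le x$, Lemma \ref{L:cheb} gives
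\begin{equation}\label{Sigma1}
\Sigma_1\ll yx^\theta\log(fxH).
\end{equation}
Insert this and \eqref{tail} in \eqref{decomp}, and take $y=x^{(1-\theta)/2}$. This proves \eqref{individual}.

\subsection{The average over moduli}
Summing \eqref{tail} over $f$ would lose a factor $F$. We use instead that a sparse set cannot concentrate in one class to each of many moduli. Put $\cL=\log(xH)$ and let $1\le y\le x$. For each $f\le F$, let $a_f$ attain the maximum in \eqref{average}. Define
\[
w(p)=\sum_{n\mid d_p,\ n>y}\mu^2(n),\qquad\lambda(k)=\#\{f\le F:k\equiv a_f\bmod f\}.
\]
Then $\sum_{f\le F}\Sigma_2=\sum_pw(p)\lambda(p)$, where $p\le x$ and $p\nmid6N_E$. A square-free integer $n$ is the least common multiple of at most $\tau_3(n)$ ordered pairs, where $\tau_3$ is the ternary divisor function. By Lemma \ref{L:split},
\[
\sum_pw(p)^2\le\sum_{n>y}\tau_3(n)\pi_n(x)\ll\frac{x\cL^3}{y}.
\]
Next, on writing $g=(f,f')$, we find
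\begin{equation}\label{lcm}
\sum_{f,f'\le F}\frac1{\varphi([f,f'])}=\sum_{f,f'\le F}\frac{\varphi(g)}{\varphi(f)\varphi(f')}\le\Bigl(\sum_{k\le F}\frac1{\varphi(k)}\Bigr)^3\ll\cL^3.
\end{equation}
Since $F^2\le x$, it follows that
\[
\sum_{k\le x}\lambda(k)^2\le\sum_{f,f'\le F}\Bigl(\frac{x}{[f,f']}+1\Bigr)\ll x\cL^3.
\]
By the Cauchy--Schwarz inequality, $\sum_{f\le F}\Sigma_2\ll x\cL^3y^{-1/2}$.

We treat $\Sigma_3$ in the same way on the Galois group. For $\sigma\in\Gamma$, let $w(\sigma)$ count the square-free $n>y$ with $\sigma|_{K_n}=1$, and let $\lambda(\sigma)$ count the $f\le F$ with $\sigma\zeta_f=\zeta_f^{a_f}$. By \eqref{deltan}, $\sum_{f\le F}\Sigma_3=\int_\Gamma w\lambda$. By \eqref{degree} and \eqref{lcm}, $\int_\Gamma w^2\ll\cL^3/y$ and $\int_\Gamma\lambda^2\ll\cL^3$. Hence $\sum_{f\le F}\Sigma_3\ll\cL^3y^{-1/2}$.

Together with \eqref{decomp} and \eqref{Sigma1}, this shows that the left side of \eqref{average} is
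\[
\ll Fyx^\theta\cL+x\cL^3y^{-1/2}.
\]
The choice $y=(x^{1-\theta}/F)^{2/3}$ completes the proof of Theorem \ref{T:uniform}.\qed

\subsection{Proof of Corollary \ref{C:main}}
For an unobstructed class with $f\le x$, Theorem \ref{T:density} gives $\dE\gg1/(f\log x)$ with an absolute constant. For $x\ge3$, the relative error in \eqref{individual} is therefore
\[
\ll_\theta f(\log H)\,x^{-(1-\theta)/2}(\log x)^3.
\]
By \cite{Liu} we may take $\theta=0.8749$, for which $(1-\theta)/2>1/16$. This gives (a). It also gives (c), because the relative error is less than $1$ at $x=C(f\log H)^{16}$ when $C$ is a large absolute constant. Part (b) follows from \eqref{average}, since $1-\theta>1/8$. Under GRH the same argument applies with $\theta=1/2$.\qed

\begin{thebibliography}{99}

\bibitem{AG} Y.~Akbal and A.~M.~G\"ulo\u glu, \emph{Cyclicity of elliptic curves modulo primes in arithmetic progressions}, Canad. J. Math. \textbf{74} (2022), 1277--1309. Statements are numbered as in arXiv:1904.08296.

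\bibitem{BPR} Y.~Bilu, P.~Parent and M.~Rebolledo, \emph{Rational points on $X_0^+(p^r)$}, Ann. Inst. Fourier \textbf{63} (2013), 957--984.

\bibitem{Brau} J.~Brau, \emph{Character sums for elliptic curve densities}, arXiv:1703.04154.

\bibitem{CS} F.~Campagna and P.~Stevenhagen, \emph{Cyclic reduction densities for elliptic curves}, Res. Number Theory \textbf{9} (2023); arXiv:2001.00028.

\bibitem{CC} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Pad\'e approximations and Diophantine geometry}, Proc. Natl. Acad. Sci. USA \textbf{82} (1985), 2212--2216.

\bibitem{Co} A.~C.~Cojocaru, \emph{On the cyclicity of the group of $\F_p$-rational points of non-CM elliptic curves}, J. Number Theory \textbf{96} (2002), 335--350.

\bibitem{CoMu} A.~C.~Cojocaru and M.~R.~Murty, \emph{Cyclicity of elliptic curves modulo $p$ and elliptic curve analogues of Linnik's problem}, Math. Ann. \textbf{330} (2004), 601--625.

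\bibitem{GL} E.~Gonz\'alez-Jim\'enez and \'A.~Lozano-Robledo, \emph{Elliptic curves with abelian division fields}, Math. Z. \textbf{283} (2016), 835--859.

\bibitem{GM} R.~Gupta and M.~R.~Murty, \emph{Cyclicity and generation of points mod $p$ on elliptic curves}, Invent. Math. \textbf{101} (1990), 225--235.

\bibitem{HB} D.~R.~Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. (2) \textbf{155} (2002), 553--595.

\bibitem{JL} N.~Jones and S.~M.~Lee, \emph{On the acyclicity of reductions of elliptic curves modulo primes in arithmetic progressions}, Rev. Mat. Iberoam. \textbf{42} (2026), 803--830.

\bibitem{Kow} E.~Kowalski, \emph{Analytic problems for elliptic curves}, J. Ramanujan Math. Soc. \textbf{21} (2006), 19--114.

\bibitem{LO} J.~C.~Lagarias and A.~M.~Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, Algebraic Number Fields (Durham, 1975), Academic Press, 1977, 409--464.

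\bibitem{LMR} S.~M.~Lee, J.~Mayle and Rakvi, \emph{Congruence obstructions in the refined Koblitz conjecture}, arXiv:2609.30573.

\bibitem{Liu} B.~Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Maz} B.~Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978), 129--162.

\bibitem{Mu} M.~R.~Murty, \emph{On Artin's conjecture}, J. Number Theory \textbf{16} (1983), 147--168.

\bibitem{OA} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Se72} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem{Se78} J.-P.~Serre, \emph{R\'esum\'e des cours de 1977--1978}, {\OE}uvres, vol.~III, Springer, 1986, 465--468.

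\bibitem{Se81} J.-P.~Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\bibitem{Sil} J.~H.~Silverman, \emph{The Arithmetic of Elliptic Curves}, 2nd ed., Springer, 2009.

\bibitem{Wong} P.-J.~Wong, \emph{Cyclicity and exponent of elliptic curves modulo $p$ in arithmetic progressions}, Q. J. Math. \textbf{75} (2024); arXiv:2307.05594.

\end{thebibliography}
\end{document}
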